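\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\qedbox}{\hfill$\Box$\vspace{2mm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{The Conley conjecture and the second closed characteristic\\
for Hamiltonian systems without second derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Conley conjecture for Hamiltonians of class $C^1$ on closed symplectically aspherical manifolds. We also prove that the boundary of every convex body in $\R^{2n}$, $n\ge2$, carries two closed characteristics, with no assumption of smoothness or strict convexity, and that the same holds for star-shaped $C^1$ hypersurfaces in $\R^4$. In particular Ekeland's multiplicity conjecture is true in $\R^4$ in its original $C^1$ form. These systems have no linearized flow, so index iteration is not available. We modify the system on a region which the relevant orbits avoid, show that the variational invariants stay the same, and draw conclusions from a one-sided comparison. As an application, the theorem of Bangert and Long on Finsler two-spheres is extended to metrics whose dual norm is $C^1$.
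\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $(M,\omega)$ be a closed connected symplectic manifold of positive dimension which is {\bf aspherical}, that is, $[\omega]$ and $c_1(M)$ vanish on $\pi_2(M)$. Put $S^1=\R/\Z$. A function $H\in C^1(S^1\times M)$ defines a continuous vector field by $\iota_{X_{H_t}}\omega=-dH_t$. For an integer $k\ge1$, a {\bf $k$-periodic orbit} is a solution $x:\R/k\Z\to M$ of
\begin{equation}\label{e:ham}
\dot x(t)=X_{H_t}(x(t)).
\end{equation}
It is {\bf simple} if it has no smaller positive integer period. If $x$ bounds a disc $\bar x$, its {\bf action} is $\int_0^kH(t,x(t))\,dt-\int\bar x^*\omega$, and its {\bf mean action} is this number divided by $k$. We write $Z_k(H)$ for the set of initial points $x(0)$ of contractible $k$-periodic orbits. It is compact. A set $Z\subset M$ is {\bf displaceable} if $\theta(\overline Z)\cap\overline Z=\emptyset$ for some smooth Hamiltonian diffeomorphism $\theta$. Finite sets are displaceable.

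The class $C^1$ is the natural one for (\ref{e:ham}), and existence theorems pass to it by approximation. Multiplicity theorems do not, because different orbits of the approximating systems may converge to iterates of a single orbit. For smooth systems, iterates are recognized by means of the Conley--Zehnder or Morse index and the splitting lemma of Gromoll and Meyer. Both require second derivatives. Lu \cite{Lu} recovered this local theory for the energy of a Finsler metric, whose integrand fails to be $C^2$ on the zero section. We consider two problems in which second derivatives may be missing everywhere, and in which the initial value problem may have many solutions.
\vspace{2mm}

\noindent{\bf Notation.} On $\R^{2n}=\C^n$ we let $J$ be multiplication by $i$ and put $\omega(u,v)=\langle Ju,v\rangle$. The {\bf area} of a Lipschitz loop $z$ is $A(z)=\frac12\int\omega(z,\dot z)$. Thus
\begin{equation}\label{e:area}
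A(z+w)=A(z)+\int\omega(z,\dot w)+A(w),
\end{equation}
and $A(z)=\pi\sum_m m|\hat z_m|^2$ for $z=\sum_m\hat z_me^{2\pi imt}$. Homology has coefficients in $\Z_2$.

\subsection{The case of time-periodic Hamiltonians}

The Conley conjecture asserts that (\ref{e:ham}) has infinitely many periodic orbits. Salamon and Zehnder \cite{SZ} proved it under a weak nondegeneracy condition. That condition was removed by Franks and Handel \cite{FH} on surfaces, by Hingston \cite{Hi2} on tori, and by Ginzburg \cite{Gi} on aspherical manifolds; see \cite{GG} for other manifolds. In dimension at least four these proofs use the linearized flow. Le Calvez \cite{LC} treated Hamiltonian homeomorphisms of surfaces. In higher dimensions low regularity can destroy periodic points: Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} constructed Hamiltonian homeomorphisms with only one fixed point. Our first result is that one derivative of $H$ is enough.

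\begin{theorem}\label{th:conley}
Every $H\in C^1(S^1\times M)$ has infinitely many contractible periodic orbits, no two of which are iterates or time shifts of the same orbit. More precisely:
\begin{description}
\item[(i)] If $Z_1(H)$ is displaceable and the contractible $1$-periodic orbits have only finitely many actions, then $H$ has a simple contractible $p$-periodic orbit for every sufficiently large prime $p$.
\item[(ii)] If every $Z_k(H)$ is displaceable, then the contractible periodic orbits have infinitely many different mean actions.
\end{description}
\end{theorem}

Note that the orbits in (i) need not be isolated. The theorem follows from an inequality for the spectral invariant $c$ of the fundamental class, which is recalled in Appendix~\ref{app}. Put
$$
H^{(k)}(t,x)=kH(kt,x),\qquad c_k(H)=c(H^{(k)}).
$$
The triangle inequality gives $c_k(H)\le kc_1(H)$. We improve this by a term linear in $k$.

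\begin{theorem}\label{th:gap}
Let $H\in C^1(S^1\times M)$ and let $Z_1(H)$ be displaceable. Then there exist $\delta>0$ and $C\ge0$ such that
$$
c_k(H)\le k\bigl(c_1(H)-\delta\bigr)+C\qquad\forall k\ge1.
$$
\end{theorem}

\subsection{The case of fixed energy}

Let $j:\R^{2n}\to[0,\infty)$ be positively homogeneous of degree one and positive away from $0$, and let $K=\{j\le1\}$. We call $K$ a {\bf convex body} if $j$ is convex, and a {\bf $C^1$ star-shaped domain} if $j$ is $C^1$ away from $0$. Let $\partial j$ be the subdifferential in the first case and $\{\nabla j\}$ in the second. A {\bf closed characteristic} of period $\tau>0$ is a Lipschitz map $x:\R/\tau\Z\to\partial K$ with
\begin{equation}\label{e:char}
\dot x(t)\in J\partial j(x(t))\quad\hbox{for a.e. }t.
\end{equation}
Then $\omega(x,\dot x)=1$ and $A(x)=\tau/2$. Closed characteristics are {\bf geometrically distinct} if their images differ.

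Ekeland \cite[p.~198]{Ek} conjectured that a convex $C^1$ hypersurface in $\R^{2n}$ carries $n$ geometrically distinct closed characteristics. Every convex body has one, by Clarke \cite{Cl}. Two were found by Ekeland and Lassoued \cite{EL}, Ekeland and Hofer \cite{EH} and Szulkin \cite{Sz}, and $[n/2]+1$ by Long and Zhu \cite{LZ}, when $\partial K$ is at least $C^2$ and has positive curvature. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} obtained $n$ for smooth dynamically convex hypersurfaces; see \cite{FZ} for recent work under conditions on mean indices. In a remark on smoothness, the authors of \cite{CGG} point out that their methods need $C^2$ regularity. They expect that in the $C^1$ case the lower bound $n$ persists for star-shaped hypersurfaces in $\R^4$ and may fail in higher dimensions. As far as we know, even a second closed characteristic has not been obtained for general convex $C^1$ hypersurfaces.

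\begin{theorem}\label{th:convex}
The boundary of every convex body in $\R^{2n}$, $n\ge2$, carries at least two geometrically distinct closed characteristics.
\end{theorem}

\begin{theorem}\label{th:star}
Let $K\subset\R^4$ be a $C^1$ star-shaped domain. If the periods of all closed characteristics are integer multiples of one number, then every point of $\partial K$ lies on a closed characteristic. In all cases $\partial K$ carries at least two geometrically distinct closed characteristics.
\end{theorem}

Theorem~\ref{th:star} confirms the expectation of \cite{CGG} for $\R^4$, and irrational ellipsoids show that the bound is sharp. For $n\ge3$ we do not reach the conjectured number $n$. That part of Ekeland's $C^1$ conjecture remains open.

The smooth case of Theorem~\ref{th:star} is due to Cristofaro-Gardiner and Hutchings \cite{CH} and Cristofaro-Gardiner and Mazzucchelli \cite{CM}; the existence of two orbits was also proved in \cite{GHHM}. Our proof adapts the counting argument of \cite{CH,CM} and the local perturbations of Irie \cite{Ir}. Embedded contact homology, on which it rests, is not available for Theorem~\ref{th:convex}, and we prove that theorem by a direct construction.

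\subsection{An application}

Let $F^*:T^*S^2\to[0,\infty)$ be fiberwise positively homogeneous of degree one, and positive and $C^1$ off the zero section. The main example is the dual norm of a Finsler metric. By a {\bf closed geodesic} we mean a periodic orbit of the Hamiltonian vector field of $F^*$ on $\{F^*=1\}$. The following extends the theorem of Bangert and Long \cite{BL}.

\begin{theorem}\label{th:finsler}
Every such $F^*$ has two closed geodesics with different images in $T^*S^2$.
\end{theorem}

\subsection{Basic idea of the proofs}

In \cite{Lu} the Lagrangian $L=F^2$ is replaced by a better one, $L^*\le L$, which differs from $L$ only where the given geodesic does not go. An Arzel\`a--Ascoli argument shows that the deformation creates no critical points nearby, so the critical groups do not change. The inequality then transfers information from $L^*$ to $L$.

Our argument resembles this scheme, with spectral invariants in place of critical groups. Suppose for simplicity that $H$ is smooth, with time-one map $\varphi$. Let $f\ge0$ vanish near $Z_1(H)$ and equal $1$ outside a displaceable set, and let $\psi$ be the time-$\delta$ map of $f$. For small $\delta$ the modification $\varphi\psi$ has no new contractible fixed points, and so $c(\varphi\psi)=c(\varphi)$. This is a one-sided comparison between $\varphi$ and the autonomous map $\psi^{-1}$. It survives iteration, since $\varphi^k\psi^k$ is a product of $k$ conjugates of $\varphi\psi$. The energy-capacity inequality, applied to $\psi^{-k}$, then produces the term $-k\delta$. Such manipulations with conjugates are familiar from work on quasi-states and conjugation-invariant norms \cite{EP,BIP}.

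For convex bodies we work with Clarke's dual principle, in which the Lagrangian is a Minkowski norm of no particular regularity. We regularize the gradient step by a convex projection, which does not change the critical points. If there is only one closed characteristic $x$, the concatenations of $k$ copies of $x$ form a sphere which is homologically essential at level $k$. On the other hand, uniqueness gives a one-sided estimate for the cost of opening $x$ into an arc. With it we push the sphere below level $k$ when $k$ is large. The opposition between a class which persists under iteration and a homotopy which kills it goes back to Bangert and Klingenberg \cite{BK} and Hingston \cite{Hi1}, and is also the pattern of \cite[\S8]{Lu}. Our spheres are analogues of the loop-product powers studied by Goresky and Hingston \cite{GH}.
\vspace{2mm}

\noindent{\bf Organization of the paper.} Section~\ref{sec:2} treats the modifications and the stability of the invariants. Theorems~\ref{th:conley} and \ref{th:gap} are proved in Section~\ref{sec:3}, Theorems~\ref{th:star} and \ref{th:finsler} in Section~\ref{sec:4}, and Theorem~\ref{th:convex} in Section~\ref{sec:5}. The results on smooth systems which we quote are stated in Appendix~\ref{app}.

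\section{The modifications and the stability of spectral invariants}\label{sec:2}

We use the notation of Appendix~\ref{app}. By (c2) the invariant $c$ extends by uniform approximation to continuous Hamiltonians. By (e1) the capacities $\mathfrak c_k$ extend to $C^1$ star-shaped domains in $\R^4$ and depend continuously on $j$, for the topology of uniform convergence on the unit sphere.

\begin{claim}\label{cl:limit}
Let $j_i\to j$ in $C^1$ on compact subsets of $\R^4\setminus\{0\}$, where all these functions define $C^1$ star-shaped domains. For large $i$ the periods of the closed characteristics of $j_i$ have a common positive lower bound. Any sequence of closed characteristics of $j_i$ with bounded periods has a subsequence which converges, together with the periods, to a closed characteristic of $j$.
\end{claim}

\noindent{\bf Proof}. The field $J\nabla j$ is continuous and nowhere zero near $\{j=1\}$. Hence there is $r>0$ such that, for large $i$ and each $q\in\{j=1\}$, we have $\langle J\nabla j_i,J\nabla j(q)\rangle>0$ on the ball of radius $r$ about $q$. No closed orbit is contained in such a ball. The speeds are uniformly bounded, so the first assertion follows. The second follows from the Arzel\`a--Ascoli theorem and the integral form of (\ref{e:char}). \qedbox

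\begin{proposition}\label{prop:spec}
\begin{description}
\item[(i)] For $H\in C^1(S^1\times M)$, the number $c_k(H)$ is the action of a contractible $k$-periodic orbit. Moreover $\bar c(H)=\lim_kc_k(H)/k$ exists and is finite.
\item[(ii)] For a $C^1$ star-shaped domain $K\subset\R^4$, the number $2\mathfrak c_k(K)$ is a finite sum of periods of closed characteristics.
\end{description}
\end{proposition}

\noindent{\bf Proof}. (i) Take smooth $H_i\to H$ in $C^1$. By (c1), $c_k(H_i)$ is the action of a contractible $k$-periodic orbit of $H_i$. A subsequence of these orbits converges in $C^1$ to an orbit of $H$, which is contractible and has action $c_k(H)$. By (c3) and (c2) we have $c_{k+l}(H)\le c_k(H)+c_l(H)$ and $|c_k(H)|\le k\max|H|$. So the limit exists.

(ii) Approximate $j$ in $C^1$ by smooth functions with nondegenerate closed characteristics, and apply (e2). By Claim~\ref{cl:limit} the number of summands is bounded, and along a subsequence each summand converges to a period for $j$. \qedbox

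The next two proposition statements are the counterparts of \cite[Claim~3.7 and Theorem~3.8]{Lu}.

\begin{proposition}\label{prop:stab}
Let $H_i$ be smooth and let $H_i\to H$ in $C^1(S^1\times M)$. Let $f\in C^\infty(M,[0,1])$ vanish on an open neighborhood $V$ of $Z_1(H)$. Then there exist $\delta>0$ and $i_0$ such that
$$
c([H_i][sf])=c([H_i])\qquad\forall i\ge i_0,\ s\in[0,\delta].
$$
\end{proposition}

\noindent{\bf Proof}. Let $\psi^s$ be the flow of $f$. Represent $[H_i][sf]$ by the isotopy which first follows $\psi$ for time $s$ and then follows the flow of $H_i$ for time one. We claim that, for $i$ large and $s$ small, every contractible closed orbit of this isotopy starts in $V$.

Otherwise, along a subsequence there are $s_i\to0$, points $q_i\notin V$, and trajectories $x_i:[0,1]\to M$ of $H_i$ from $\psi^{s_i}(q_i)$ to $q_i$, such that the resulting loops are contractible. A further subsequence converges in $C^1$ to a solution $x$ of (\ref{e:ham}) with $x(0)=x(1)\notin V$. The loop $x$ is contractible, which contradicts $Z_1(H)\subset V$.

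An orbit starting in $V$ is at rest during the first part of the isotopy, and $f$ vanishes there. So its action is the action of a contractible $1$-periodic orbit of $H_i$. By (c1)--(c3), the function $s\mapsto c([H_i][sf])$ is continuous and takes values in a nowhere dense set. Hence it is constant. \qedbox

\begin{proposition}\label{prop:stab2}
Let $K\subset\R^4$ be a $C^1$ star-shaped domain, all of whose periods lie in $a\Z$ for some $a>0$. If some $q\in\partial K$ lies on no closed characteristic, then $\mathfrak c_{k+1}(K)>\mathfrak c_k(K)$ for every $k\ge0$.
\end{proposition}

\noindent{\bf Proof}. Put $\tau_0=2\mathfrak c_{k+1}(K)+1$. The union $Z$ of the closed characteristics of period at most $\tau_0$ is compact by Claim~\ref{cl:limit}, and $q\notin Z$. Choose a smooth function $f:\R^4\setminus\{0\}\to[0,1]$, homogeneous of degree zero, which is positive at $q$ and vanishes on an open cone $V\supset Z$. For $0\le s<1$ let
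$$
j_s=(1-sf)j\le j,\qquad K_s=\{j_s\le1\}\supset K.
$$
For small $s$, Claim~\ref{cl:limit} shows that all closed characteristics of $K_s$ of period at most $\tau_0$ lie in $V$. They are therefore closed characteristics of $K$. By Proposition~\ref{prop:spec}(ii), the continuous function $s\mapsto2\mathfrak c_{k+1}(K_s)$ takes values in $a\Z$ for small $s$, and so it is constant there.

Fix such an $s>0$. The interior of $K_s$ contains a closed ball, of some radius $r>0$, which is disjoint from $K$. Approximating $K$ from inside and $K_s$ from outside, we obtain from (e3) that
$\mathfrak c_{k+1}(K)=\mathfrak c_{k+1}(K_s)\ge\mathfrak c_k(K)+\pi r^2$. \qedbox

\section{Proofs of Theorems~\ref{th:conley},~\ref{th:gap}}\label{sec:3}

\noindent{\bf Proof of Theorem~\ref{th:gap}}. Choose a displaceable open set $U\supset Z_1(H)$. Choose $f\in C^\infty(M,[0,1])$ which vanishes near $Z_1(H)$ and satisfies ${\rm supp}(1-f)\subset U$. Let $H_i$, $\delta$ and $i_0$ be as in Proposition~\ref{prop:stab}. For $i\ge i_0$ put $\varphi=[H_i]$ and $\psi=[\delta f]$, so that $c(\varphi\psi)=c(\varphi)$.

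In any group we have
$$
\varphi^k\psi^k=\bigl(\varphi^{k-1}(\varphi\psi)\varphi^{-(k-1)}\bigr)\,\varphi^{k-1}\psi^{k-1}.
$$
By (c3) and induction it follows that
\begin{equation}\label{e:power}
c(\varphi^k\psi^k)\le k\,c(\varphi\psi)=k\,c(\varphi).
\end{equation}
Next, $\psi^{-k}=[k\delta(1-f)-k\delta]$. Thus (c2) and (c4) give
\begin{equation}\label{e:bump}
c(\psi^{-k})\le C(U)-k\delta.
\end{equation}
Combining (\ref{e:power}), (\ref{e:bump}) and (c3) we get
$$
c_k(H_i)=c(\varphi^k)\le c(\varphi^k\psi^k)+c(\psi^{-k})\le k\bigl(c_1(H_i)-\delta\bigr)+C(U).
$$
Since $\delta$ and $C(U)$ do not depend on $i$, we may let $i\to\infty$. \qedbox

\noindent{\bf Proof of Theorem~\ref{th:conley}}. We have $Z_1(H^{(k)})=Z_k(H)$ and $c_l(H^{(k)})=c_{kl}(H)$. Apply Theorem~\ref{th:gap} to $H^{(k)}$ and let $l\to\infty$. This gives
\begin{equation}\label{e:strict}
\frac{c_k(H)}{k}>\bar c(H)\quad\hbox{whenever $Z_k(H)$ is displaceable.}
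\end{equation}
By Proposition~\ref{prop:spec}(i) the left sides are mean actions, and they converge to $\bar c(H)$. This proves (ii).

We turn to (i). The $1$-periodic orbits have bounded length, so they lie in finitely many free homotopy classes. Hence, for all large primes $p$, a $1$-periodic orbit with contractible $p$-th iterate is itself contractible. Suppose that such a prime $p$ is not the period of a simple contractible orbit. Then $Z_p(H)=Z_1(H)$, and $c_p(H)/p$ belongs to the finite set $\mathcal S$ of actions of contractible $1$-periodic orbits. Choose $\eta>0$ such that $\mathcal S$ does not meet the open interval $(\bar c(H),\bar c(H)+\eta)$. By (\ref{e:strict}) we have $c_p(H)/p\ge\bar c(H)+\eta$, and this is possible for only finitely many $p$.

Finally, either there are infinitely many contractible $1$-periodic orbits, or (i) applies. This proves the first assertion of the theorem. \qedbox

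\section{Proofs of Theorems~\ref{th:star},~\ref{th:finsler}}\label{sec:4}

Since solutions of (\ref{e:char}) need not be unique, the following fact requires a proof.

\begin{lemma}\label{lem:iter}
Let $K\subset\R^{2n}$ be a convex body or a $C^1$ star-shaped domain. Let $x:\R/\tau\Z\to\partial K$ be an injective closed characteristic, with image $X$. Then every Lipschitz solution $y:\R\to X$ of (\ref{e:char}) has the form $y(t)=x(t+\theta)$.
\end{lemma}

\noindent{\bf Proof}. Write $y=x\circ\vartheta$ with $\vartheta:\R\to\R$ continuous. Given $s<t$, let $\gamma$ be the Lipschitz loop which follows $y$ from time $s$ to time $t$, and returns along $x$ from the parameter $\vartheta(t)$ to the parameter $\vartheta(s)$. It is contractible in $X$. The projection of $X$ to any complex coordinate line has measure zero, so the projection of $\gamma$ has winding number zero about almost every point. By Green's formula $A(\gamma)=0$. On the other hand $2A(\gamma)=(t-s)-(\vartheta(t)-\vartheta(s))$. \qedbox

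A closed characteristic of least period is injective, because a double point would cut off a closed characteristic of smaller period. Suppose that one of least period exists and that all closed characteristics have the same image. Then, by Lemma~\ref{lem:iter}, they are all time shifts of iterates of that one.
\vspace{2mm}

\noindent{\bf Proof of Theorem~\ref{th:star}}. Suppose that all periods lie in $a\Z$ and that some point of $\partial K$ lies on no closed characteristic. Propositions~\ref{prop:spec}(ii) and \ref{prop:stab2} give $\mathfrak c_k(K)\ge ka/2$. As $K$ is contained in a ball, this contradicts (e1) and (e4). The first assertion follows.

In particular closed characteristics exist, and by Claim~\ref{cl:limit} one of them has least period. If they all had the same image, all periods would be multiples of the least one. The first assertion would then say that $\partial K$ is a circle, which is absurd. \qedbox

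\noindent{\bf Proof of Theorem~\ref{th:finsler}}. There is a smooth double covering $\Pi$ from $\R^4\setminus\{0\}$ to the complement of the zero section in $T^*S^2$, homogeneous of degree two, which pulls the Liouville form back to $\omega(z,dz)$; see \cite{HP}. Put $j=(F^*\circ\Pi)^{1/2}$. The solutions of (\ref{e:char}) on $\{j=1\}$ are the lifts of the orbits of $F^*$ on $\{F^*=1\}$. So closed geodesics exist by Theorem~\ref{th:star}. As in Claim~\ref{cl:limit}, one of them has least period $a$, and it is injective. Its preimage consists of one or two disjoint injective closed characteristics, of period $2a$ or $a$.

If no closed geodesic had another image, Lemma~\ref{lem:iter} would show that all periods on $\{j=1\}$ lie in $a\Z$. By Theorem~\ref{th:star} the hypersurface $\{j=1\}$ would be the union of at most two circles, which is impossible. \qedbox

\section{Proof of Theorem~\ref{th:convex}}\label{sec:5}

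\subsection{The dual functional}

Let $K$ be a convex body, and define the Minkowski norm
$$
F(v)=\max_{y\in K}\omega(y,v).
$$
Then $j(y)=\max\{\omega(y,v)\,|\,F(v)\le1\}$, and the maximum is attained exactly for $v\in J\partial j(y)$. Hence a Lipschitz loop $x$ is a closed characteristic if and only if
\begin{equation}\label{e:char2}
x(t)\in K\quad\hbox{and}\quad\omega(x(t),\dot x(t))=F(\dot x(t))=1\quad\hbox{for a.e. }t.
\end{equation}

Let $E$ be the Hilbert space of loops $z:S^1\to\R^{2n}$ of mean zero with finite norm $\|z\|^2=2\pi\sum|m||\hat z_m|^2$. The area is a quadratic form on $E$ with $|A(z)|\le\frac12\|z\|^2$. Put
$$
\Lambda=\{z\in E\,|\,z\hbox{ is Lipschitz and }F(\dot z)\le1\hbox{ a.e.}\}.
$$
This convex set is compact both in $E$ and in the uniform topology, and the two topologies agree on it. A point $z\in\Lambda$ is {\bf critical} if $dA(z)[w-z]\le0$ for all $w\in\Lambda$. If $A(z)>0$, the {\bf level} of $z$ is $1/(2A(z))$. We write $\Lambda^{\le b}$ and $\Lambda^{<b}$ for the sets of points of positive area whose level is at most $b$ and less than $b$, respectively.

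For a Lipschitz loop $z$ on any interval, of length $L(z)=\int F(\dot z)>0$, we define $\nu(z)\in\Lambda$ as follows. Reparametrize $z$ on $[0,1]$ with constant $F$-speed, keeping its initial point, divide by $L(z)$, and subtract the mean value. If $A(z)>0$, then
\begin{equation}\label{e:level}
\nu(z)\hbox{ has level }\ \frac{L(z)^2}{2A(z)}.
\end{equation}
The map $\nu$ is continuous for the $W^{1,1}$ topology. Indeed, $W^{1,1}$ convergence gives uniform convergence of the loops and of their arclength functions, and the elements of $\Lambda$ have a common Lipschitz constant.

\begin{lemma}\label{lem:crit}
The critical points of level $\tau$ are the loops $\nu(x)$, where $x$ is a closed characteristic of period $\tau$. There is a closed characteristic of least period $\tau_1$, and $\Lambda^{<\tau_1}=\emptyset$.
\end{lemma}

\noindent{\bf Proof}. Let $x$ be a closed characteristic of period $\tau$. For $w\in\Lambda$ we have $\int_0^1\omega(x(\tau t),\dot w(t))\,dt\le1$, with equality for $w=\nu(x)$. So $\nu(x)$ is critical, and its level is $\tau$ by (\ref{e:level}).

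Conversely, let $z$ be critical with $A(z)>0$. Then $\dot z$ maximizes $\int\omega(z,u)$ among all $u$ with $F(u)\le1$ and $\int u=0$. Since $0$ is an interior point of $\{F\le1\}$, the last constraint has a Lagrange multiplier. That is, for a suitable translate $y=z+y_0$ we have $\eta(t):=-J\dot y(t)\in\partial j(y(t))$ for a.e. $t$.

The function $s\mapsto j(y(s))-\langle\eta(t),y(s)\rangle$ is nonnegative and vanishes at $s=t$. Hence $(j\circ y)'(t)=\langle\eta(t),\dot y(t)\rangle=0$ for a.e. $t$. Thus $j\circ y$ is constant, with value $\int\omega(y,\dot y)=2A(z)=:1/\tau$. Therefore $x(t)=\tau y(t/\tau)$ is a closed characteristic, and $\nu(x)=z$.

The last assertion follows by maximizing $A$ on $\Lambda$. \qedbox

Let $T(z)$ be the point of $\Lambda$ nearest to $z+\nabla A(z)$ in $E$. The map $T:\Lambda\to\Lambda$ is continuous, and its fixed points are the critical points. For $w=T(z)-z$, the defining property of the projection gives $dA(z)[w]\ge\|w\|^2$. Hence
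\begin{equation}\label{e:mono}
A(z+sw)\ge A(z)+\tfrac s2\|w\|^2\qquad\forall s\in[0,1].
\end{equation}
So $T$ maps each sublevel set into itself, is homotopic there to the identity, and strictly lowers the level of noncritical points.

\begin{lemma}\label{lem:def}
Suppose that $(a,b]$ contains no critical level. Let $U\subset\Lambda$ be an open set which contains $\Lambda^{<a}$ and all critical points of level $a$. Then $T^m(\Lambda^{\le b})\subset U$ for all large $m$.
\end{lemma}

\noindent{\bf Proof}. The compact sets $T^m(\Lambda^{\le b})$ decrease to a compact set $Y$ with $T(Y)=Y$. It suffices to show that $Y\subset U$. A point of maximal level in $Y$ has the form $T(z)$ with $z\in Y$, and (\ref{e:mono}) forces $T(z)=z$. So the maximal level is at most $a$, and every point of $Y$ of level $a$ is critical. \qedbox

We now argue by contradiction. After rescaling $K$, Lemmas~\ref{lem:crit} and \ref{lem:iter} allow us to make the following assumption.
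\vspace{2mm}

\noindent{\bf Assumption U}. There is an injective closed characteristic $x$ of period $1$, with image $X$, and every closed characteristic is a time shift of an iterate of $x$.
\vspace{2mm}

The critical levels are then the positive integers. The critical set at level $k$ is the circle
$$
\mathcal O_k=\bigl\{\nu\bigl(x(\theta+\cdot)|_{[0,k]}\bigr)\,\big|\,\theta\in S^1\bigr\},
$$
on which the {\bf phase} $\theta$ is a coordinate.

Let $S_k$ be the unit sphere of $\C^k$. For $\zeta\in S_k$ write $\zeta_l=(r_l/k)^{1/2}e^{2\pi i\theta_l}$, and put $\sigma=\sum_l(r_l-1)^2$. Thus $\sum r_l=k$ and $\sum r_l^2=k+\sigma$. Define a loop $z_\zeta$ on $[0,k]$ by
\begin{equation}\label{e:family}
z_\zeta(l-1+s)=r_l\bigl(x(\theta_l+s)-x(\theta_l)\bigr),\qquad s\in[0,1],\ l=1,\dots,k.
\end{equation}
It depends continuously on $\zeta$ in $W^{1,1}$, and $L(z_\zeta)=k$, $2A(z_\zeta)=k+\sigma$. Hence we get a continuous map
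$$
f_k:S_k\to\Lambda^{\le k},\qquad f_k(\zeta)=\nu(z_\zeta),
$$
and $f_k(\zeta)$ has level $k^2/(k+\sigma)$. The restriction of $f_k$ to $\{\zeta_k=0\}$ is $f_{k-1}$.

Suppose that $f_k(\zeta)$ is the point of $\mathcal O_k$ with phase $\theta$. Then all $r_l=1$, and each $x(\theta_l+\cdot)-x(\theta+\cdot)$ is constant. This constant is zero, because the difference has mean zero. So $\theta_l=\theta$. Consequently
\begin{equation}\label{e:diag}
f_k^{-1}(\mathcal O_k)=\Delta:=\{\zeta\in S_k\,|\,\zeta_1=\dots=\zeta_k\},
\end{equation}
and $f_k:\Delta\to\mathcal O_k$ is a homeomorphism.

Theorem~\ref{th:convex} follows from the next two propositions, which contradict each other when $n\ge2$.

\begin{proposition}\label{prop:essential}
Under Assumption U, for all $k\ge1$ and $b\in(k,k+1)$, the class $(f_k)_*[S_k]$ is nonzero in $H_{2k-1}(\Lambda^{\le b},\Lambda^{<k})$.
\end{proposition}

\begin{proposition}\label{prop:kill}
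Under Assumption U, if $n\ge2$ and $k$ is large, then $f_k$ is homotopic in $\Lambda^{\le k+1/2}$ to a map into $\Lambda^{<k}$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:essential}}

We use induction on $k$. Suppose that the class vanishes for some $b\in(k,k+1)$.

Extend the phase to a continuous map $\mathcal N\to S^1$ on an open neighborhood $\mathcal N$ of $\mathcal O_k$ in $\Lambda$. Let $\alpha\in H^1(\mathcal N)$ be the pullback of the generator, and put $U=\Lambda^{<k}\cup\mathcal N$. By Lemma~\ref{lem:def} there is $m\ge1$ with $T^m(\Lambda^{\le b})\subset U$. By (\ref{e:mono}) and (\ref{e:diag}), $g=T^m\circ f_k$ is a map of pairs
$$
g:(S_k,S_k\setminus\Delta)\to(U,\Lambda^{<k}).
$$
It agrees with $f_k$ on $\Delta$, and $g_*[S_k]=0$.

Let $W$ be an open tubular neighborhood of $\Delta$ with $g(W)\subset\mathcal N$. Let $\mu\in H_{2k-1}(W,W\setminus\Delta)$ correspond to $[S_k]$. By excision $g_*\mu=0$ in $H_{2k-1}(\mathcal N,\mathcal N\cap\Lambda^{<k})$. Hence
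$$
g_*(g^*\alpha\cap\mu)=\alpha\cap g_*\mu=0.
$$
The class $g^*\alpha$ generates $H^1(W)$. By the Thom isomorphism, $g^*\alpha\cap\mu$ is the class of a normal disc of $\Delta$. The hemisphere $D=\{\zeta\in S_k\,|\,\zeta_k\in[0,\infty)\}$ meets $\Delta$ transversally in one interior point. So it represents the same class in $H_{2k-2}(S_k,S_k\setminus\Delta)$, and
\begin{equation}\label{e:disc}
g_*[D,\partial D]=0\quad\hbox{in }H_{2k-2}(U,\Lambda^{<k}).
\end{equation}

If $k=1$, then $D$ is a point and $\Lambda^{<1}=\emptyset$, so (\ref{e:disc}) is false. If $k\ge2$, then $\partial D=S_{k-1}$, and $g|_{\partial D}=T^m\circ f_{k-1}$ is homotopic to $f_{k-1}$ in $\Lambda^{<k}$. Applying the boundary operator to (\ref{e:disc}), we find that $(f_{k-1})_*[S_{k-1}]=0$ in $H_{2k-3}(\Lambda^{<k})$. Chains have compact support, so this class already vanishes in $\Lambda^{\le b'}$ for some $b'\in(k-1,k)$. This contradicts the induction hypothesis. \qedbox

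\subsection{Proof of Proposition~\ref{prop:kill}}

We shall open each of the $k$ loops in (\ref{e:family}) slightly, so that their endpoints travel once around a slow loop.
\vspace{2mm}

\noindent{\bf Step 1}. {\it The cost of opening one loop.}

For $w\in L^\infty(S^1,\R^{2n})$ put
$$
\mathcal E(w)=\int_0^1\bigl[F(\dot x+w)-\omega(x,\dot x+w)\bigr]dt.
$$
By (\ref{e:char2}) this functional is convex and nonnegative, and $\mathcal E(0)=0$.

\begin{claim}\label{cl:open}
For every $\varepsilon>0$ there is a Lipschitz map $\R^{2n}\ni v\mapsto w_v\in L^\infty(S^1,\R^{2n})$, positively homogeneous of degree one, such that $\int_0^1w_v=v$ for all $v$ and $\mathcal E(w_v)\le\varepsilon|v|$ for all sufficiently small $v$.
\end{claim}

\noindent{\bf Proof}. The function $\phi(v)=\inf\{\mathcal E(w)\,|\,\int w=v\}$ is finite, convex and nonnegative, and $\phi(0)=0$. Let $\omega(y_0,\cdot)$ be a subgradient of $\phi$ at $0$. Then $\mathcal E(w)\ge\omega(y_0,\int w)$ for all $w$. Testing with constant vectors supported on arbitrary measurable sets, we obtain for a.e. $t$
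$$
F(v)\ge\omega(x(t)+y_0,v)-\omega(y_0,\dot x(t))\qquad\forall v\in\R^{2n}.
$$
Scaling $v$ to infinity gives $x(t)+y_0\in K$. Taking $v=0$ gives $\omega(y_0,\dot x)\ge0$, and this function vanishes because its integral is zero. By (\ref{e:char2}), $x+y_0$ is a closed characteristic. So $X+y_0=X$ by Assumption U, and $y_0=0$.

A finite convex function with a unique subgradient at $0$ is differentiable there. Hence $\phi(v)=o(|v|)$. Let $e_1,\dots,e_{2n}$ be the standard basis. Choose $\delta>0$ and $w_m^\pm$ with $\int w_m^\pm=\pm\delta e_m$ and $\mathcal E(w_m^\pm)\le\varepsilon\delta/(2n)$. Put
$$
w_v=\delta^{-1}\sum_{m=1}^{2n}\bigl(\max(v_m,0)\,w_m^++\max(-v_m,0)\,w_m^-\bigr).
$$
For $\sum|v_m|\le\delta$ the required estimate follows from the convexity of $\mathcal E$. \qedbox

\noindent{\bf Step 2}. {\it The choice of the slow loop.}

Put $\rho=\max|x|$, and let $\mathcal B$ be the closed ball of radius $2\rho$ in $L^\infty(S^1,\R^{2n})$. For $\beta\in\mathcal B$ and a Lipschitz loop $p:S^1\to\R^{2n}$ put
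$$
G(\beta,p)=\int_0^1\omega(\beta,\dot p)\,dt-A(p).
$$

\begin{claim}\label{cl:slow}
Let $n\ge2$. There exist $C_0,\eta>0$ and a continuous map
$$
[0,2]\times\mathcal B\ni(\lambda,\beta)\mapsto p_{\lambda,\beta}\in W^{1,\infty}(S^1,\R^{2n}),
$$
with $p_{0,\beta}=0$, $p_{\lambda,\beta}(0)=0$ and $\|\dot p_{\lambda,\beta}\|_\infty\le C_0$, such that
\begin{description}
\item[(i)] $G(\beta,p_{\lambda,\beta})\le1/100$ for all $\lambda$ and $\beta$;
\item[(ii)] $G(\beta,p_{2,\beta})\le-1$ if $\beta$ is within $L^2$ distance $\eta$ of a measurable map $S^1\to X$.
\end{description}
\end{claim}

\noindent{\bf Proof}. The set $X-X$ is a Lipschitz image of a two-torus, so it has measure zero in $\R^{2n}$. This is the only place where $n\ge2$ is used. Choose $\xi\notin X-X$ with $4\rho|\xi|\le1/100$, and put $d={\rm dist}(X,X-\xi)>0$.

For $\kappa>0$ let $P_\kappa>0$ be the Poisson kernel on $S^1$, with Fourier coefficients $e^{-|m|/\kappa}$. The operator $Bh=\kappa(h-P_\kappa*h)$ is bounded on $L^\infty$. It has Fourier multipliers
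$$
\mu_m=\kappa(1-e^{-|m|/\kappa}),\qquad0\le\mu_m\le\min(\kappa,|m|).
$$
Put
\begin{equation}\label{e:Q}
Q(h)=\int_0^1\langle h,Bh\rangle=\sum_m\mu_m|\hat h_m|^2=\frac\kappa2\int_0^1\!\!\int_0^1P_\kappa(s-t)|h(s)-h(t)|^2\,ds\,dt.
\end{equation}
For the indicator function of a half circle this identity reads
$$
\kappa\int_0^{1/2}\!\!\int_{1/2}^1P_\kappa(s-t)\,ds\,dt=\sum_{m\ {\rm odd}}\frac{\mu_m}{\pi^2m^2}.
$$
The right side tends to infinity with $\kappa$. We may therefore fix $\kappa$, and then closed intervals $I_0\subset(0,\frac12)$ and $I_1\subset(\frac12,1)$, such that
\begin{equation}\label{e:log}
d^2\kappa\int_{I_0}\!\int_{I_1}P_\kappa(s-t)\,ds\,dt\ge5.
\end{equation}

Choose a Lipschitz function $\chi:S^1\to[0,1]$ of total variation $2$, equal to $0$ on $I_0\cup\{0\}$ and to $1$ on $I_1$. Given $\beta$, put $h=\beta-\chi\xi$. Since $Bh$ has mean zero, there is a loop $q$ with $q(0)=0$ and $\dot q=-JBh$. Define
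$$
p_{\lambda,\beta}=\lambda\chi\xi,\qquad p_{1+\lambda,\beta}=\chi\xi+\lambda q\qquad(0\le\lambda\le1).
$$
This family is continuous, and its derivatives are uniformly bounded.

A loop contained in a line has zero area. So for $0\le\lambda\le1$ we have $G(\beta,p_{\lambda,\beta})\le4\rho|\xi|\le1/100$. Next, $\int\omega(h,\dot q)=-Q(h)$ and
$$
|A(q)|\le\sum_{m\ne0}\frac{\mu_m^2|\hat h_m|^2}{4\pi|m|}\le\frac{Q(h)}{4\pi}.
$$
By (\ref{e:area}) it follows that
\begin{equation}\label{e:gain}
G(\beta,p_{1+\lambda,\beta})=G(\beta,\chi\xi)-\lambda Q(h)-\lambda^2A(q)\le\frac1{100}-\frac\lambda2Q(h).
\end{equation}
This proves (i).

If $\beta$ takes values in $X$, then $h$ takes values in $X$ on $I_0$ and in $X-\xi$ on $I_1$. So $Q(h)\ge5$ by (\ref{e:Q}) and (\ref{e:log}). Since $Q^{1/2}$ is a seminorm bounded by $\kappa^{1/2}\|\cdot\|_{L^2}$, there is $\eta>0$ such that $Q(h)\ge4$ for all $\beta$ as in (ii). Now (ii) follows from (\ref{e:gain}). \qedbox

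\noindent{\bf Step 3}. {\it The level of the modified loops.}

Apply Claim~\ref{cl:open} with $\varepsilon=1/(100C_0)$. None of the choices made so far depends on $k$. The error terms below refer to $k\to\infty$, and they are uniform in $\zeta$ and $\lambda$.

Let $\zeta\in S_k$ satisfy $\sigma\le1/4$, so that $1/2\le r_l\le3/2$ for all $l$. Let $\beta$ be the step function equal to $\beta_l=r_lx(\theta_l)$ on $[(l-1)/k,l/k)$. It lies in $\mathcal B$ and depends continuously on $\zeta$. Its $L^2$ distance from the step function with values $x(\theta_l)$ is at most $\rho(\sigma/k)^{1/2}$. So Claim~\ref{cl:slow}(ii) applies to it when $k$ is large.

For $\lambda\in[0,2]$ put
$$
p=p_{\lambda,\beta},\qquad v_l=p(l/k)-p((l-1)/k),
$$
so that $|v_l|\le C_0/k$. Define $y:[0,k]\to\R^{2n}$ by $y(0)=0$ and
$$
\dot y(l-1+s)=w_{v_l}(\theta_l+s),\qquad s\in[0,1].
$$
Then $y(l)=p(l/k)$, and in particular $y$ is closed. The loop $z_{\zeta,\lambda}=z_\zeta+y$ depends continuously on $(\zeta,\lambda)$ in $W^{1,1}$, and $z_{\zeta,0}=z_\zeta$.

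Put $\gamma_l=\int_0^1\omega(x,w_{v_l})\,dt$, which is $O(1/k)$. By the homogeneity of $F$ and of $v\mapsto w_v$ we have $L(z_{\zeta,\lambda})=k+L'$, where
$$
L'=\sum_l\gamma_l+\sum_lr_l\,\mathcal E(w_{v_l/r_l}).
$$
For large $k$, Claim~\ref{cl:open} shows that the last sum lies between $0$ and $\varepsilon\sum|v_l|\le1/100$. By (\ref{e:area}) and (\ref{e:family}) we have $A(z_{\zeta,\lambda})=\frac12(k+\sigma)+A'$, where
$$
A'=\sum_lr_l\gamma_l-\sum_l\omega(\beta_l,v_l)+A(y).
$$

Here $\sum\omega(\beta_l,v_l)=\int_0^1\omega(\beta,\dot p)\,dt$. The loops $y(k\,\cdot)$ and $p$ have bounded length and are at uniform distance $O(1/k)$, so $A(y)=A(p)+O(1/k)$. By the Cauchy--Schwarz inequality $\sum|1-r_l|\le(k\sigma)^{1/2}$, so $\sum(1-r_l)\gamma_l=O(k^{-1/2})$. Thus $L'$ and $A'$ are bounded, and
$$
L'-A'\le G(\beta,p)+\frac1{100}+O(k^{-1/2}).
$$
By (\ref{e:level}), for large $k$ the level of $\nu(z_{\zeta,\lambda})$ is
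\begin{equation}\label{e:final}
\frac{(k+L')^2}{k+\sigma+2A'}=k-\sigma+2(L'-A')+O(1/k)\le k-\sigma+2G(\beta,p_{\lambda,\beta})+\frac3{100}.
\end{equation}

\noindent{\bf Step 4}. {\it The homotopy.}

Choose a continuous function $\Theta:[0,\infty)\to[0,2]$ which equals $2$ on $[0,1/8]$ and $0$ on $[1/4,\infty)$. For $s\in[0,1]$ define
$$
f_k^s(\zeta)=\begin{cases}\nu(z_{\zeta,\,s\Theta(\sigma)})&\hbox{if }\sigma\le1/4,\\ f_k(\zeta)&\hbox{if }\sigma\ge1/4.\end{cases}
$$
This is a homotopy with $f_k^0=f_k$. There are three cases.
\begin{itemize}
\item If $\sigma\ge1/4$, the level is $k^2/(k+\sigma)<k$ for all $s$.
\item If $1/8\le\sigma\le1/4$, then by (\ref{e:final}) and Claim~\ref{cl:slow}(i) the level is at most $k-1/8+1/20<k$ for all $s$.
\item If $\sigma\le1/8$, the level is at most $k+1/20$ for all $s$, for the same reason. At $s=1$ it is less than $k-1$, by (\ref{e:final}) and Claim~\ref{cl:slow}(ii).
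\end{itemize}
Hence the homotopy stays in $\Lambda^{\le k+1/2}$ and ends in $\Lambda^{<k}$. This proves Proposition~\ref{prop:kill}, and with it Theorem~\ref{th:convex}. \qedbox

\appendix

\section{Appendix: The spectral invariants of smooth systems}\label{app}

Let $(M,\omega)$ be as in the introduction. For $H\in C^\infty(S^1\times M)$, let $[H]$ be the pair consisting of the homotopy class of its Hamiltonian isotopy, with fixed endpoints, and the mean value of $H$ over $S^1\times M$. These pairs form the group $\mathcal G=\widetilde{\rm Ham}(M,\omega)\times\R$. A product is represented by the concatenation of the isotopies, and $[H^{(k)}]=[H]^k$. We also write $c(H)$ for $c([H])$.

\begin{theorem}[Schwarz \cite{Sch}; for (c4) see \cite{FGS,EP}]
The spectral invariant of the fundamental class is a function $c:\mathcal G\to\R$ with the following properties.
\begin{description}
\item[(c1)] $c(H)$ is the action of a contractible $1$-periodic orbit of $H$. The set of these actions is nowhere dense in $\R$.
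\item[(c2)] $c(0)=0$, $c(H+a)=c(H)+a$ for $a\in\R$, and $|c(H)-c(H')|\le\max|H-H'|$.
\item[(c3)] $c(\varphi\psi)\le c(\varphi)+c(\psi)$ and $c(\psi\varphi\psi^{-1})=c(\varphi)$ for all $\varphi,\psi\in\mathcal G$.
\item[(c4)] For every displaceable open set $U$ there is a constant $C(U)\ge0$ such that $c(H)\le C(U)$ for all $H$ supported in $S^1\times U$.
\end{description}
\end{theorem}

\begin{theorem}[Hutchings \cite{Hu}]
The ECH capacities $0=\mathfrak c_0(K)\le\mathfrak c_1(K)\le\cdots<\infty$ of smooth star-shaped domains $K\subset\R^4$ have the following properties.
\begin{description}
\item[(e1)] $\mathfrak c_k(rK)=r^2\mathfrak c_k(K)$ for $r>0$, and $\mathfrak c_k(K)\le\mathfrak c_k(K')$ if $K\subset K'$.
\item[(e2)] If the closed characteristics of $K$ are nondegenerate, which holds for a $C^\infty$ dense set of domains, then $\mathfrak c_k(K)$ is a finite sum of their areas, with repetitions allowed.
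\item[(e3)] If $K$ and a closed ball of radius $r$ are disjoint subsets of the interior of $K'$, then $\mathfrak c_{k+1}(K')\ge\mathfrak c_k(K)+\pi r^2$.
\item[(e4)] If $K$ is a ball, then $\mathfrak c_k(K)=O(\sqrt k)$ as $k\to\infty$.
\end{description}
\end{theorem}

\end{document}
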